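\documentclass[10pt, a4paper]{article}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Rtn}{\mathbf{R}^{2n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Dif}{\mathrm{D}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\Re}{\mathbf{Re}\,}
\renewcommand{\Im}{\mathbf{Im}\,}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Classifying the Regularizations of a Special Lagrangian Variety
with Transverse Double Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact special Lagrangian submanifold with boundary of
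$\Rtn$, or of any Calabi-Yau manifold of complex dimension $n \geq 2$,
immersed with finitely many transverse double points. It is shown that
$M$ is a limit of embedded minimal Lagrangian submanifolds if and only
if every double point satisfies the angle criterion. When the
criterion fails, $M$ is not a limit of embedded oriented minimal
submanifolds of any kind. Furthermore, all the special Lagrangian
integral currents near $M$ with boundary on a natural family of
scaffolds are determined: they are parametrized by a cohomology class
and by one independent flux for each double point satisfying the
criterion. For closed $M$, the same argument shows that Joyce's
sufficient condition for regularizability is also necessary.
\end{abstract}

\tableofcontents

\section{Introduction}

A Calabi-Yau structure on a symplectic manifold $(X,\omega)$ of
dimension $2n$ is a complex $n$-form $\Omega$, holomorphic for a
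compatible complex structure, such that $(\omega,\Omega)$ is isomorphic
at each point to the standard pair on $\C^n=\Rtn$. Harvey and Lawson
\cite{hl} proved that $\Re\Omega$ is a calibration. The submanifolds
and integral currents that it calibrates are called \emph{special
Lagrangian}. Up to orientation, they are those on which both $\omega$
and $\Im\Omega$ vanish. Smooth compact ones form smooth moduli spaces,
by work of McLean \cite{mclean} in the closed case and of Butscher
\cite{b1} in the presence of a boundary. To compactify these spaces,
one must know which singular objects are limits of smooth ones, and in
how many ways.

The simplest singularity is a transverse double point. Butscher
\cite{b2} showed that two special Lagrangian submanifolds with boundary
of $\Rtn$, $n\geq3$, meeting at one such point can be approximated by
smooth minimal Lagrangian submanifolds, provided that their tangent
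planes satisfy an \emph{angle criterion}. His proof glues in one of the
necks found by Lawlor \cite{lawlor}. It leaves open the case $n=2$ and
the case in which the criterion fails. Gluing theorems under the same
criterion were proved for closed submanifolds by Y.-I.~Lee \cite{yilee},
D.~Lee \cite{dlee} and Joyce \cite{joyce}, and for conifolds in $\C^n$
by Pacini \cite{pacini}. Joyce allows many double points, subject to a
balancing condition on the sizes of the necks.

These theorems construct some of the nearby submanifolds, but do not
say whether there are others. A full neighbourhood of a singular
special Lagrangian variety was determined by Imagi \cite{imagi} for a
different singularity, namely a single stable $T^2$-cone in dimension
three. Such a result requires a classification of the possible
blow-ups. For a pair of planes, the smooth exact special Lagrangian
blow-ups were classified by Imagi, Joyce and Oliveira dos Santos
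\cite{ijo}. Recently Li and Wang \cite{lw}, following work of J.~Lee
\cite{jlee}, classified all stationary integral cycles asymptotic to a
pair that satisfies the angle criterion. They leave the other
area-minimizing pairs to future work. The present paper treats those
pairs, and then determines a full neighbourhood of any special
Lagrangian variety with transverse double points.

\begin{defn}
A \emph{nodal special Lagrangian} is a special Lagrangian immersion of
a compact $n$-manifold $M$ into $X$ which is an embedding except for
finitely many transverse double points, none of them on $\partial M$.
The associated current is also denoted by $M$. It is
\emph{regularizable} if it is the limit, as a current and as a
varifold, of compact, embedded, oriented minimal Lagrangian
submanifolds whose boundaries converge to $\partial M$ in the Hausdorff
distance.
\end{defn}

The components of the manifold $M$ will be $M_1,\dots,M_\ell$, and the
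double points will be numbered $e=1,\dots,k$. At a double point there
are unitary coordinates on the tangent space of $X$ in which
$\Omega=\dif z^1\wedge\dots\wedge\dif z^n$ and the two tangent planes
of $M$ are
\begin{equation}\label{eqn:planes}
P_1=\R^n,\qquad P_2=\diag(\me^{\mi\theta_1},\dots,\me^{\mi\theta_n})\R^n,
\qquad 0<\theta_j<\pi,\qquad \sum\theta_j=m\pi .
\end{equation}
Both planes are oriented by $\Re\Omega$. Exchanging them replaces the
integer $m$ by $n-m$, so the two sheets will be ordered to make $m\leq
n/2$. The \emph{angle criterion} is the condition $m=1$. It holds
automatically when $n=2$ or $3$. To the $e$-th double point assign the
set
\[
K_e=\begin{cases}
\C & \text{if } n=2,\\
[0,\infty) & \text{if } n\geq3 \text{ and the angle criterion holds},\\
\{0\} & \text{if the angle criterion fails}.
\end{cases}
\]

The boundary will be controlled as in \cite{b1,b2}.

\begin{defn}
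A \emph{scaffold} for $M$ is a symplectic submanifold $W\subset X$ of
codimension two which contains $\partial M$, and to which the inward
unit conormal $Z$ of $\partial M$ is symplectically orthogonal.
\end{defn}

Scaffolds always exist. Each scaffold belongs to a family $W_b$, with
$b\in\R^\ell$ small and $W_0=W$ near $\partial M$, obtained by
displacing it by the amount $b_\nu$ near $\partial M_\nu$. Let
$\mathcal M$ be the space of pairs $(b,T)$ in which $T$ is a special
Lagrangian integral current with boundary on $W_b$. The current $T$ is
assumed to be a $C^{1,\beta}$ graph near its boundary, but no
regularity, exactness or topological condition is imposed elsewhere. A
current $T$ near $M$ has a \emph{period} $y(T)\in H^1(M;\R)$, and a
\emph{flux} $c_e(T)$ at each double point. Precise definitions are
given in Section 2.

\begin{mainthm}
Let $M$ be a nodal special Lagrangian in a Calabi-Yau manifold of
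complex dimension $n\geq2$. Suppose that each component of $M$ has
non-empty boundary (as is automatic in $\Rtn$), and let $W$ be a
scaffold for $M$.
\begin{enumerate}
\item $M$ is regularizable if and only if every double point satisfies
the angle criterion. If some double point does not, then there is no
approximating sequence even when the Lagrangian condition is dropped.

\item The map $(b,T)\mapsto\big(y(T),c_1(T),\dots,c_k(T)\big)$ is a
homeomorphism from a neighbourhood of $(0,M)$ in $\mathcal M$ onto a
neighbourhood of the origin in
\[
H^1(M;\R)\times K_1\times\dots\times K_k .
\]

\item Every $T$ in this neighbourhood is a nodal special Lagrangian.
It has one double point for each $e$ with $c_e(T)=0$ and no others.
When $c_e(T)\neq0$, the $e$-th double point is replaced by a smooth
neck.
\end{enumerate}
\end{mainthm}

\noindent\textsc{Remarks:} (1) The Main Theorem of \cite{b2} follows by
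taking $X=\Rtn$, $\ell=2$, $k=1$, $y=0$ and $c_1>0$. The submanifolds
obtained here have the same phase as $M$, whereas in \cite{b2} the
phase is allowed to change. (2) The fluxes are independent of each
other, so the sizes of different necks need not be comparable.

\medskip In low dimensions, transversality can be dispensed with as
well.

\begin{cor}\label{cor:low}
Let $n=2$ or $3$, and let $M_1,\dots,M_\ell$ be compact embedded
special Lagrangian submanifolds with boundary of $\Rtn$, meeting in any
manner. Then $M_1+\dots+M_\ell$ is regularizable.
\end{cor}

When there is no boundary, or when the scaffold is a fixed complex
hypersurface, the fluxes obey a conservation law. Form a directed graph
with one vertex for each component $M_\nu$ and one edge for each double
point, running from the component of the first sheet to that of the
second. For $c\in\R^k$ put
\[
(\partial c)_\nu=\sum_{e\text{ leaving }\nu}c_e
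-\sum_{e\text{ entering }\nu}c_e .
\]

\begin{thm}\label{thm:fixed}
Let $n\geq3$, let $\Omega_s$ be a smooth family of Calabi-Yau
structures on $(X,\omega)$ defined for $s$ near $0\in\R^N$, and let $M$
be a nodal special Lagrangian for $\Omega_0$. Suppose that either
$\partial M=\emptyset$, or $W$ is a scaffold with $\Im\Omega_s|_W=0$
for all $s$. Consider the space of pairs $(s,T)$ in which $T$ is a
special Lagrangian integral current for $\Omega_s$, without boundary or
with boundary on $W$ respectively. Then $(s,T)\mapsto(s,y(T),c(T))$ is
a homeomorphism from a neighbourhood of $(0,M)$ onto a neighbourhood of
the origin in
\[
\Big\{(s,y,c)\in\R^N\times H^1(M;\R)\times\prod_eK_e\;:\;
(\partial c)_\nu=\int_{M_\nu}\Im\Omega_s\ \text{ for all }\nu\Big\},
\]
and Part 3 of the Main Theorem holds.
\end{thm}

\begin{cor}\label{cor:joyce}
A closed nodal special Lagrangian in a compact Calabi-Yau manifold of
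complex dimension $n\geq3$ is a limit of closed embedded special
Lagrangian submanifolds if and only if every double point satisfies the
angle criterion and every edge of its graph lies on a directed cycle.
\end{cor}

The sufficiency in Corollary \ref{cor:joyce} is due to Joyce
\cite[\S9]{joyce}; the necessity is the new part. Theorem
\ref{thm:fixed} also completes his description of wall-crossing.
Suppose that $M$ consists of two rational homology spheres meeting
once, that the angle criterion holds, and that $\int_M\Im\Omega_s=0$.
Then there is exactly one special Lagrangian integral cycle near $M$
when $\int_{M_1}\Im\Omega_s\geq0$, and there is none when
$\int_{M_1}\Im\Omega_s<0$.

The classification theorem of the preprint \cite{lw} is quoted as
Theorem \ref{thm:lw}, and is used at the double points that satisfy the
angle criterion. The proof that the criterion is necessary does not
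depend on it.

\section{Preliminaries}

\subsection{Outline of the Proof}

No approximate solution is constructed and no weighted function spaces
are needed. Section 3 describes the possible blow-ups at a double
point. The new ingredient there is a rigidity theorem for pairs of
planes that violate the angle criterion, proved by averaging over
linear changes of the metric. Section 4 deduces that a stationary cycle
near a double point consists either of two smooth sheets or of a single
neck. This step is in the spirit of the bubbling analysis in
\cite{imagi}.

Section 5 solves a boundary value problem near one double point, with
prescribed Dirichlet data and flux. Periods and fluxes give local
coordinates on moduli spaces of smooth special Lagrangians, as in
\cite{hitchin,joyce}. In combination with Section 4, this makes the
space of necks a finite covering of the space of data. The number of
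sheets is found to be one by deforming to a flat, rotationally
symmetric problem, which gives existence and uniqueness together.
Section 6 joins the local solutions to the rest of $M$ by matching
Cauchy data, a method familiar from \cite{mp}.

Fix $\beta\in(0,1)$. Schauder theory is used as in \cite{gt}, and the
monotonicity formula and the compactness theorems for integral currents
and varifolds as in \cite{simon}. Two further standard facts will be
used repeatedly.

\medskip\noindent\textsc{Allard's Theorem} \cite{allard}\textsc{:}
Suppose that integral varifolds, stationary for a smoothly convergent
sequence of metrics, converge in an open set to a smooth submanifold of
multiplicity one. Then on compact subsets they are eventually smooth,
and the convergence is smooth. This applies to special Lagrangian
currents converging in the flat norm, away from their boundaries,
because their mass measures $\|T\|(f)=T(f\,\Re\Omega)$ then converge.

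\medskip\noindent\textsc{Implicit Function Theorem:} Let $G(x,\mu)$ be
a continuous map into a Banach space, where $x$ lies in an open subset
of a Banach space and $\mu$ in a metric space. Suppose that
$G(x_0,\mu_0)=0$, that $G$ is differentiable in $x$, and that $\Dif_xG$
is continuous at $(x_0,\mu_0)$ and invertible there. Then for $\mu$
near $\mu_0$ the equation $G=0$ has a unique solution $x(\mu)$ near
$x_0$, and $x(\mu)$ is continuous.

\subsection{Coordinates and Boundary Conditions}

Throughout, $\Omega_s$ is a family as in Theorem \ref{thm:fixed}; for
the Main Theorem take $N=0$. Write points of $\Rtn$ as $z=(q,p)$ and
put
\[
\|z\|=\max\{|q|,|p|\},\qquad U=\{\|z\|<1\}.
\]
Near a double point there are Darboux coordinates,
$\omega=\sum\dif q^j\wedge\dif p^j$, in which the two sheets of $M$ are
the planes $P_1=\{p=0\}$ and $P_2=\{q=0\}$. After a linear change, the
unitary coordinates of \eqref{eqn:planes} at the origin are
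\begin{equation}\label{eqn:normal}
z^j=\frac{q^j+\me^{\mi\theta_j}p^j}{\sqrt{\sin\theta_j}}\,.
\end{equation}
Rescale $X$ so that these charts are defined on $2U$, are disjoint, and
meet $M$ only in the two planes. Let $D_i=P_i\cap U$, oriented as $M$
is. For a map $f$ from a subset of $\R^n$ to $\R^n$, also regarded as a
1-form, define the graphs
\[
G_1(f)=\{(x,f(x))\},\qquad G_2(f)=\{(-f(x),x)\},
\]
oriented by projection to $P_1$ and $P_2$. They are Lagrangian exactly
when the 1-form $f$ is closed.

A \emph{Weinstein chart} for a Lagrangian $L$ is a symplectic local
diffeomorphism from a neighbourhood of the zero section of $T^*L$ to
$X$ which extends the immersion. A chart given over a neighbourhood of
a closed subset of $L$ extends over $L$, after that neighbourhood is
shrunk. Indeed, Moser's argument with the fibrewise homotopy operator
makes no change where the map is already symplectic.

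\begin{lemma}
There is a Weinstein chart $\Phi$ for $M$ which is given by $G_1$ and
$G_2$ near the closed discs $\bar D_i$ of every double point, and which
maps $\{\xi\in T^*M|_{\partial M}:\xi(Z)=0\}$ onto a neighbourhood of
$\partial M$ in $W$.
\end{lemma}

\begin{proof}
It suffices to construct $\Phi$ near $\partial M$, which is done as in
\cite{b1}. The boundary is Lagrangian in $W$, and $Z$ trivializes the
symplectic normal bundle of $W$ near it. The Lagrangian and symplectic
neighbourhood theorems identify a neighbourhood of $\partial M$ with an
open set in $T^*\partial M\times T^*\R$, in such a way that
$W=T^*\partial M\times\{0\}$ and $Z=\partial/\partial t$, where $t$ is
the coordinate of $\R$. Now $M$ is tangent to the zero section along
$\partial M$. It is thus the graph of a closed form over $\partial
M\times[0,\eps)$ which vanishes at $t=0$. Fibrewise translation by this
form is the required chart.
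\end{proof}

Graphs of 1-forms over $M$ will always be taken using $\Phi$. Define
\[
W_b=\Phi\big(\{\xi\in T^*M|_{\partial M}\,:\,
\xi(Z)=b_\nu\text{ over }\partial M_\nu\}\big).
\]
These are symplectic submanifolds of codimension two. Note that for
$b=0$ this formula produces a scaffold from any Weinstein chart.

\begin{defn}\label{defn:moduli}
Fix a compact neighbourhood $X'$ of $M$ in $X$, a thin closed collar
$\mathcal C$ of $\partial M$, and a thin tube
$\mathcal O=\Phi(\{\xi\in T^*M|_{\mathcal C}:|\xi|<\rho\})$. An
integral current $T$ supported in $X'$ has \emph{boundary on $W_b$} if
its restriction to $\mathcal O$ is the graph of a closed form
$\alpha\in C^{1,\beta}(\mathcal C)$, if $\partial T$ is the graph of
$\alpha$ over $\partial M$, and if $\alpha(Z)=b_\nu$ on $\partial
M_\nu$. Convergence of such currents means flat convergence of $T$
together with $C^{1,\beta}$ convergence of $\alpha$. If $\partial
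M=\emptyset$, this is just flat convergence of cycles in $X'$.
\end{defn}

\subsection{Periods and Fluxes}

Let $\Gamma=\partial Y$ be an $(n-1)$-cycle in one of the charts $2U$.
Its \emph{flux} is
\[
c(\Gamma)=\int_Y\Im\Omega\quad(n\geq3),\qquad
c(\Gamma)=\int_Y(\Im\Omega-\mi\,\omega)\quad(n=2),
\]
where $\Omega$ is the Calabi-Yau structure under consideration. This
does not depend on the choice of $Y$ in the chart. It vanishes if
$\Gamma$ bounds a special Lagrangian current there. When $n=2$, its
imaginary part is $\int_\Gamma p\cdot\dif q$, which equals the period
of $f$ if $\Gamma$ is a loop in $G_i(f)$.

Let $M_0$ be the complement in $M$ of the $2k$ discs, so that $\partial
M_0=\partial M\cup\Sigma$ with $\Sigma$ a union of spheres. A special
Lagrangian current $T$ near $M$ in the sense of Definition
\ref{defn:moduli} is, away from small neighbourhoods of the double
points, the graph of a closed form $\alpha$ that is small in
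$C^{1,\beta}$. This follows from Allard's Theorem in the interior. Near
$\partial M$ it holds by definition, since monotonicity keeps the part
of $T$ outside $\mathcal O$ away from $\partial M$. At the $e$-th
double point, let $\Gamma_i$ be the graph of $\alpha$ over $\partial
D_i$. Since $\Gamma_1+\Gamma_2$ bounds the part of $T$ in $U$, one can
define
\[
c_e(T)=c(\Gamma_1)=-c(\Gamma_2).
\]

If $n\geq3$, put $y(T)=[\alpha]\in H^1(M_0;\R)=H^1(M;\R)$. If $n=2$,
let $\vartheta_1$ and $\vartheta_2$ be the multiples of the angular
form with periods $1$ on $\partial D_1$ and $-1$ on $\partial D_2$.
Choose closed forms $\tau_e$ on $M_0$ which equal $\vartheta_i$ near
the two circles of the $e$-th double point and vanish near the other
circles. They exist because $H^2(M;\R)=0$ in the Main Theorem. The form
$\alpha-\sum(\Im c_e)\tau_e$ has no periods on $\Sigma$, so it defines
a class $y(T)\in H^1(M;\R)$. To treat all dimensions together, set
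$\vartheta_i=\tau_e=0$ when $n\geq3$.

Finally, choose closed forms $\alpha_y$ on $M$, depending linearly on
their class $y$ and vanishing near the closed discs. Then
\begin{equation}\label{eqn:decomp}
\alpha=\alpha_y+\sum_e(\Im c_e)\,\tau_e+\dif u ,
\end{equation}
where $u\in C^{2,\beta}(M_0)$ is unique up to locally constant
functions.

\subsection{The Linearized Operator}

In a Weinstein chart for $L$, let $F(\sigma)$ be the pull-back of
$\Im\Omega$ by the graph of a closed form $\sigma$, divided by a volume
form. It is a smooth function of $x$, $\sigma$ and $\Dif\sigma$. If $L$
is special Lagrangian, then the graph of a small $\sigma$ is special
Lagrangian exactly when $F(\sigma)=0$. In that case the contraction of
$\Im\Omega$ with the deformation field of $\sigma$ restricts to
$\star\sigma$ on $L$ \cite{mclean}. Consequently, for the Riemannian
volume form,
\begin{equation}\label{eqn:lin}
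\Dif F(0)\,\dif u=\Delta_Lu,\qquad
\frac{\dif}{\dif t}\Big|_{t=0}\Re c(\Gamma_{t\sigma})
=\int_\Gamma\star\sigma ,
\end{equation}
where $\Gamma_{t\sigma}$ is the graph of $t\sigma$ over a cycle
$\Gamma\subset L$.

\section{The Local Models}

\subsection{The Lawlor Necks}

Given oriented $n$-planes $P,Q$ in Euclidean $\Rtn$, there are an
orthonormal basis $e_j,f_j$ and unique angles
$0\leq\gamma_1\leq\dots\leq\gamma_n\leq\pi-\gamma_{n-1}$ such that
$P=\bigwedge e_j$ and $Q=\bigwedge(\cos\gamma_j\,e_j+\sin\gamma_j\,f_j)$.
The angles depend continuously on $P$ and $Q$. By the theorem of Nance
\cite{nance} and Lawlor \cite{lawlor}, a transverse pair $P+Q$ is
area-minimizing if and only if
\begin{equation}\label{eqn:LN}
\gamma_n\leq\gamma_1+\dots+\gamma_{n-1}.
\end{equation}

\begin{lemma}\label{lemma:angles}
For the planes \eqref{eqn:planes}, equality holds in \eqref{eqn:LN} if
$m=1$, and the inequality is strict if $2\leq m\leq n-2$.
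\end{lemma}

\begin{proof}
If $m=1$ and the $\theta_j$ are in increasing order, then
$(\gamma_j)=(\theta_1,\dots,\theta_{n-1},\pi-\theta_n)$ and equality
holds. In general, choose $\psi_j\in\{\theta_j,\theta_j-\pi\}$ with
$|\psi_j|\leq\pi/2$, and order these by increasing absolute value. If
$\sum\psi_j$ is an odd multiple of $\pi$, change the choice of
$\psi_n$. Then $\sum\psi_j\in2\pi\mathbf Z$, so that
$P_2=\diag(\me^{\mi\psi_j})\R^n$ as an oriented plane and
$\gamma_j=|\psi_j|$.

Suppose that $\gamma_n\geq\sum_{j<n}\gamma_j$. Then
$|\sum\psi_j|\leq2\gamma_n<2\pi$, so $\sum\psi_j=0$. It follows that
exactly $m$ of the $\psi_j$ are negative, and that
$\psi_1,\dots,\psi_{n-1}$ all have the sign opposite to that of
$\psi_n$. Hence $m=1$ or $m=n-1$.
\end{proof}

Suppose that $m=1$. For $n\geq3$, the \emph{Lawlor necks} asymptotic to
$P_1+P_2$ are the special Lagrangian embeddings of $\R\times\mathbf
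S^{n-1}$ given by
\[
z^j=x^j\sqrt{a_j^{-1}+t^2}\;\me^{\mi\psi_j(t)},\qquad
\psi_j(t)=\int_{-\infty}^t\frac{a_j\,|\lambda|\,\dif\lambda}
{(1+a_j\lambda^2)\sqrt{\prod_l(1+a_l\lambda^2)-1}}\,,
\]
where $|x|=1$ and the constants $a_j>0$ are such that
$\psi_j(\infty)=\theta_j$. For $n=2$, the form $\Re\Omega$ is the
K\"ahler form of a second complex structure, for which $P_i$ is the
kernel of a complex linear function $w_i$. The Lawlor necks are then
the conics $w_1w_2=a$ with $a\neq0$.

\begin{lemma}\label{lemma:neckflux}
Let $\Gamma$ be the graph, in the end of a Lawlor neck asymptotic to
$P_1$, over the boundary of a large disc in $P_1$. Then $c(\Gamma)>0$
if $n\geq3$, and $c(\Gamma)\neq0$ if $n=2$.
\end{lemma}

\begin{proof}
For $n\geq3$, the cycle $\Gamma$ is homologous in the neck to
$\{t=0\}$. Since $\psi_j(0)=\theta_j/2$, this sphere bounds the image
of the unit ball $B^n$ under $\diag(a_j^{-1/2}\me^{\mi\theta_j/2})$.
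Thus $c(\Gamma)=\mathrm{Vol}(B^n)\prod a_j^{-1/2}$. For $n=2$, the form
$\Im\Omega-\mi\omega$ is a non-zero multiple of $\dif w_1\wedge\dif
w_2$ or of its conjugate, and $\int_\Gamma w_1\,\dif w_2=\pm2\pi\mi a$.
\end{proof}

An integral cycle $T$ in $\Rtn$ is \emph{stationary} if its varifold
is. It is \emph{asymptotic} to $P+Q$ if $R^{-1}T\to P+Q$, as currents
and as varifolds, when $R\to\infty$.

\begin{thm}[Li--Wang {\cite[Theorem 1.1]{lw}}]\label{thm:lw}
Let $n\geq2$ and let $P,Q$ be transverse oriented $n$-planes in $\Rtn$
for which equality holds in \eqref{eqn:LN}. Then every stationary
integral cycle asymptotic to $P+Q$ is a translate of $P+Q$ or of a
Lawlor neck asymptotic to $P+Q$.
\end{thm}

\subsection{Rigidity when the Angle Criterion Fails}

The next theorem covers all the remaining area-minimizing transverse
pairs, special Lagrangian or not. Its first step is the area
computation of J.~Lee \cite[Theorem 3.5]{jlee}; see also
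\cite[\S7]{efm}. The averaging in its second step appears to be new.
Under stronger conditions on the angles, Lawlor \cite[\S6.4]{lawlor2}
and Liu \cite{liu} proved by a different method that transverse
intersections of area-minimizing submanifolds persist.

\begin{thm}\label{thm:rigid}
Let $n\geq3$ and let $P,Q$ be transverse oriented $n$-planes in $\Rtn$
for which \eqref{eqn:LN} is strict. Then every stationary integral
cycle $T$ asymptotic to $P+Q$ is a translate of $P+Q$.
\end{thm}

\begin{proof}
\textsc{Step 1:} \emph{$T$ has no excess area.} The following
description of the ends is standard and uses no condition on the angles
(see \cite{aa} and \cite[Theorem 3.3]{jlee}, or the proof of
\cite[Lemma 2.1]{lw}). Outside a compact set, $T$ consists of normal
graphs over $P$ and $Q$ of functions with
$f=\mathrm{const}+O(|x|^{2-n})$ and $\Dif f=O(|x|^{1-n})$. The two
limiting affine planes meet by transversality, so after a translation
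both constants vanish.

Cut off both ends of $T$ at $|x|=R$. By stationarity, $n$ times the
mass of the bounded part is the boundary integral of $\langle
z,\mathbf n\rangle$, where $\mathbf n$ is the outward conormal. On each
boundary sphere,
\[
\langle z,\mathbf n\rangle=R+O\big(R|\Dif f|^2+|f||\Dif f|\big),
\]
and the area element differs from the flat one by a factor
$1+O(|\Dif f|^2)$. The mass is therefore
$2\mathrm{Vol}(B^n)R^n+O(R^{2-n})$. Now attach the graphs of
$\chi(|x|/R)f$ over $R\leq|x|\leq2R$, where $\chi$ is a fixed smooth
function with $\chi(1)=1$ and $\chi(2)=0$. Their areas exceed those of
the flat annuli by $O(R^{2-n})$. Call the resulting current $T_R$, and
let $C_R$ be the sum of the discs of radius $2R$ in $P$ and $Q$. Then
\begin{equation}\label{eqn:excess}
\partial T_R=\partial C_R,\qquad \Mass(T_R)-\Mass(C_R)\longrightarrow0 .
\end{equation}

\noindent\textsc{Step 2:} \emph{All nearby linear images of $T$ are
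area-minimizing.} Since \eqref{eqn:LN} is strict, there is
$\eps\in(0,1)$ such that $A(P)+A(Q)$ is area-minimizing for every
linear map $A$ with $|A-I|<\eps$ in the operator norm. For these $A$,
\[
E_R(A):=\Mass(A_\#T_R)-\Mass(A_\#C_R)\geq0 .
\]
The mass of $A_\#Y$ is the integral over $Y$ of $|\Lambda^nA(\xi)|$,
where $\xi$ is the unit tangent $n$-vector of $Y$. The orthogonal group
acts transitively on unit simple $n$-vectors, so the Haar average
\[
J(A)=\int_{O(2n)}\big|\Lambda^n(O^{-1}AO)(\xi)\big|\,\dif O
\]
does not depend on $\xi$. By Fubini's theorem and \eqref{eqn:excess},
\begin{equation}\label{eqn:average}
\int_{O(2n)}E_R(O^{-1}AO)\,\dif O=J(A)\,E_R(I)\longrightarrow0 .
\end{equation}

Let $Y$ be any compactly supported integral $n$-cycle, and put
\[
H(A)=\max\big\{0,\;\Mass(A_\#T_R)-\Mass(A_\#(T_R+Y))\big\}.
\]
This is independent of $R$ for large $R$, and is continuous in $A$.
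Since $A_\#C_R$ is area-minimizing and has the same boundary as
$A_\#(T_R+Y)$, one has $0\leq H(A)\leq E_R(A)$ whenever $|A-I|<\eps$.
This condition on $A$ is invariant under orthogonal conjugation, so
\eqref{eqn:average} gives $\int H(O^{-1}AO)\,\dif O=0$. Hence $H(A)=0$.
As $Y$ was arbitrary, $A_\#T$ is area-minimizing.

\medskip\noindent\textsc{Step 3:} \emph{$T$ is flat.} At a regular
point of $T$ with tangent plane $\Pi$, regard the second fundamental
form as a bilinear form on $\Pi$ with values in $\Rtn/\Pi$. This form
is affinely invariant. The minimality of $A_\#T$ says that its trace
vanishes with respect to the inner product $\langle
A\cdot,A\cdot\rangle|_\Pi$. These inner products fill an open set, so
the second fundamental form is zero. In particular, $T=P+Q$ outside a
compact set.

Since $T$ is area-minimizing, its singular set $\mathcal Z$ is closed
and has dimension at most $n-2$ \cite{almgren}. Thus
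$P\setminus\mathcal Z$ is connected. The points near which the support
of $T$ coincides with $P$ form a non-empty, open and closed subset of
$P\setminus\mathcal Z$. So the support contains $P$, and likewise $Q$.
The density of $T$ at the origin is then at least two, which is its
density at infinity. By monotonicity $T$ is a cone, and so $T=P+Q$.
\end{proof}

\section{The Structure near a Double Point}

\subsection{A Decay Estimate}

Before a blow-up can be compared with the models of Section 3, one must
show that the tangent planes do not drift between the scale of the
blow-up and scale one. Fix a set of metrics on $\{\|z\|\leq\frac12\}$
which is precompact in the smooth topology on metrics. A graph $G_i(f)$
is minimal for one of them exactly when
\begin{equation}\label{eqn:mss}
g^{jl}(x,f,\Dif f)\,\partial_j\partial_lf=B(x,f,\Dif f).
\end{equation}
Here $g^{jl}$ is the inverse of the induced metric and $B$ comes from
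the ambient Christoffel symbols. Both have uniformly bounded
derivatives when $|\Dif f|\leq1$. Write
\[
[f](x)=|x|^{-1}|f(x)|+|\Dif f(x)|+|x||\Dif^2f(x)| .
\]

\begin{lemma}\label{lemma:decay}
For every sufficiently large $\Lambda$ there are $C>0$ and
$\kappa\in(0,\frac12]$ with the following property. If $r\geq0$ and $f$
solves \eqref{eqn:mss} on $\{r<|x|<\frac12\}$ with $[f]\leq1/\Lambda$,
then
\[
|x||\Dif^2f(x)|\leq C\big((r/|x|)^\kappa+|x|^\kappa\big).
\]
\end{lemma}

\begin{proof}
Let $E(t)=\sup_{|x|=t}t|\Dif^2f|$. The first claim is that, for large
$\Lambda$,
\begin{equation}\label{eqn:three}
E(t)\leq\tfrac12\sup_{[t/\Lambda,\,\Lambda t]}E+\Lambda t
\qquad\text{whenever }\Lambda r<t<\Lambda^{-2}.
\end{equation}
Otherwise there are counterexamples $(f,t)$ for a sequence
$\Lambda\to\infty$. Subtract an affine function from $f(tx)/(tE(t))$ to
obtain a function $\tilde f$ which vanishes to first order at a fixed
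unit vector. Then
\[
|\Dif^2\tilde f|\leq2/|x|\quad\text{on }\Lambda^{-1}\leq|x|\leq\Lambda,
\qquad \sup_{|x|=1}|\Dif^2\tilde f|=1 .
\]
Along a subsequence, the coefficients of the rescaled equation converge
to constants in $C^1_{loc}(\R^n\setminus\{0\})$. Its right hand side
tends to zero in the same sense, because $t/E(t)<1/\Lambda$. By the
Schauder estimates, a subsequence of the $\tilde f$ converges in
$C^2_{loc}$ to a function whose components are harmonic for a constant
metric. The gradient of the limit grows at most logarithmically at the
origin, so the limit is bounded there and the singularity is removable.
Its second derivatives are entire harmonic functions which decay at
infinity, so they vanish. This contradicts the normalization and proves
\eqref{eqn:three}.

Now let $d\geq0$ be the largest integer with
$\Lambda^{d+2}\leq\min\{t/r,\,t^{-1/2}\}$. If there is none, the lemma
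is trivial at radius $t$. Otherwise \eqref{eqn:three} can be applied
$d$ times in succession, and gives
\[
E(t)\leq2^{-d}+2\Lambda^dt\leq2^{-d}+2t^{1/2}.
\]
The lemma follows with $\kappa=\log2/(2\log\Lambda)$.
\end{proof}

\subsection{Two Sheets or One Neck}

\begin{thm}\label{thm:structure}
Let $g_j\to g$ be smoothly convergent metrics on $U$, where $g(0)$ is
the Euclidean metric of the coordinates \eqref{eqn:normal}. Let $T_j$
be integral currents without boundary in $U$, stationary for $g_j$,
which converge to $D_1+D_2$ as currents and as varifolds. After passing
to a subsequence, one of the following holds in $\{\|z\|\leq\frac34\}$.
\begin{enumerate}
\item Each $T_j$ is the sum of two smooth graphs, which converge
smoothly to $D_1$ and $D_2$. They meet transversally at exactly one
point.
\item The angle criterion holds, and each $T_j$ is a smoothly embedded
copy of $[0,1]\times\mathbf S^{n-1}$. There are $\zeta_j\to0$ and
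$r_j\to0$ such that $r_j^{-1}(T_j-\zeta_j)$ converges smoothly on
compact sets to a translate of a Lawlor neck asymptotic to $P_1+P_2$,
and such that the part of $T_j$ in $\{\|z-\zeta_j\|>r_j\}$ consists of
two annular graphs.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a large $\Lambda$ as in Lemma \ref{lemma:decay}, for the translates
of the $g_j$ by vectors of norm at most $\frac18$. Call a pair
$(\zeta,r)$, with $\|\zeta\|\leq\frac18$ and $0\leq r\leq\frac18$,
\emph{good} for $T_j$ if
\[
T_j-\zeta=G_1(f_1)+G_2(f_2)\quad\text{in }\{r<\|z\|<\tfrac12\},
\qquad\text{with }[f_i]\leq1/\Lambda .
\]
The set of good pairs is closed. By Allard's Theorem, $(0,r)$ is good
for each fixed small $r>0$ once $j$ is large. Let $(\zeta_j,r_j)$ be a
good pair with the least possible radius. Then $r_j\to0$. Also
$\zeta_j\to0$, because a translate of $P_1\cup P_2$ by a non-zero
vector contains points with $|q|=|p|\neq0$, and these cannot be limits
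of points on such graphs.

For each fixed $t>0$, the graphing functions tend smoothly to zero on
$\{t\leq|x|\leq\frac12\}$. Integrate the estimate of Lemma
\ref{lemma:decay} inwards from $|x|=t$ to bound $\Dif f_i$. Then
integrate outwards from $|x|=r_j$, where $|f_i|\leq r_j$, to bound
$f_i$. Since $t$ is arbitrary, there are $\eps_j\to0$ with
\begin{equation}\label{eqn:nodrift}
[f_i](x)\leq C(r_j/|x|)^\kappa+\eps_j\qquad\text{for }r_j<|x|<\tfrac12 .
\end{equation}

Suppose that $r_j=0$ along a subsequence. Then $T_j$ is the sum of two
Lipschitz graphs through $\zeta_j$, with Lipschitz constants tending to
zero. Each is stationary across $\zeta_j$, by a cut-off argument using
$n\geq2$. Allard's Theorem, applied to each graph separately, gives the
first alternative.

Suppose instead that $r_j>0$. Monotonicity bounds the masses of
$r_j^{-1}(T_j-\zeta_j)$ on compact sets. A subsequence therefore
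converges to an integral cycle $T_\infty$ as a current, and to an
integral varifold $V$ which is stationary for $g(0)$. By
\eqref{eqn:nodrift}, the blow-downs of both converge to $P_1+P_2$. If
$V$ has a point of density at least two, then it is a cone about that
point, and so is a translate of the pair of planes. If not, then $V$
has density one almost everywhere. By Allard's Theorem the convergence
is then smooth near almost every point, so that $V$ is the varifold of
$T_\infty$. Now Lemma \ref{lemma:angles} and Theorems \ref{thm:lw} and
\ref{thm:rigid} apply. Thus in all cases either $V$ is a translate of
the pair of planes, or the angle criterion holds and $V$ is a translate
of a Lawlor neck. In the latter case, Allard's Theorem gives the second
alternative.

It remains to exclude the case where $V$ is the pair of planes
translated by some vector $\zeta$. Consider the pair
$(\zeta_j+r_j\zeta,\,r_j/2)$, and measure $z$ from this new centre. For
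large $R$, \eqref{eqn:nodrift} shows that the new graphing functions
satisfy $[f_i]\leq C'(R^{-\kappa}+\eps_j)$ on
$\{Rr_j\leq\|z\|\leq\frac14\}$, with $C'$ independent of $R$ and $j$.
Fix $R$ so that $C'R^{-\kappa}<1/(2\Lambda)$. On
$\{r_j/2\leq\|z\|\leq Rr_j\}$ and on $\{\frac14\leq\|z\|\leq\frac12\}$,
Allard's Theorem shows that the current consists of two graphs with
$[f_i]\to0$. So the new pair is good for large $j$, which contradicts
the choice of $r_j$.
\end{proof}

\section{The Local Boundary Value Problem}

\subsection{The Space of Local Solutions}

Fix one double point and write $K=K_e$. If the angle criterion holds,
join $\Omega_0$ to a flat, symmetric structure by an arc $\mathcal I$
of Calabi-Yau structures on $(2U,\omega)$, as follows. First pull
$\Omega_0$ back by $z\mapsto tz$, divide by $t^n$, and let $t$ decrease
from $1$ to $0$. This ends at the constant structure
\eqref{eqn:normal}. Then move the angles $\theta_j$ linearly to
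$\pi/n$. The oriented discs $D_i$ are special Lagrangian along the
whole arc. If the angle criterion fails, let $\mathcal I$ consist of
$\Omega_0$ alone.

The parameter $\mu$ will range over the union of $\mathcal I$ and a
small closed ball of parameters $s$, joined at $\Omega_0$. By
convention, $s=0$ on $\mathcal I$. Let $\mathcal
A=\{\frac12\leq|x|\leq1\}$ and $S=\{|x|=1\}$.

\begin{defn}
The space $\mathcal S$ consists of the pairs $(\mu,T)$ with the
following properties. The integral current $T$ is supported in $\bar U$
and is calibrated by $\Re\Omega_\mu$. In $\{\|z\|>\frac12\}$ it equals
$G_1(\alpha_1)+G_2(\alpha_2)$ for closed forms $\alpha_i\in
C^{1,\beta}(\mathcal A)$ with $|\alpha_i|<\frac14$. Its boundary is the
sum $\Gamma_1+\Gamma_2$ of the graphs over $S$. The topology is that of
convergence of $\mu$, flat convergence of $T$ and $C^{1,\beta}$
convergence of the $\alpha_i$. The \emph{size} of $(\mu,T)$ is
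\[
|s|+|\alpha_1|_{C^{1,\beta}(\mathcal A)}+|\alpha_2|_{C^{1,\beta}(\mathcal A)}
+\mathcal F(T-D_1-D_2),
\]
where $\mathcal F$ is the flat norm.
\end{defn}

With $c=c(\Gamma_1)$, one can write $\alpha_i=(\Im c)\vartheta_i+\dif
h_i$, where $h_i$ has mean zero on $S$. Put
$\varphi=(h_1|_S,h_2|_S)$. This belongs to the Banach space $\mathcal
E$ of pairs of $C^{2,\beta}$ functions on $S$ with mean zero. The
triple $(\mu,\varphi,c)$ will be called the \emph{data} of $(\mu,T)$.
It depends continuously on $(\mu,T)$.

Fix a small $\delta_0>0$ such that the equation $F_\mu(\alpha)=0$ for a
graph over $P_i$ is uniformly elliptic whenever $|s|$ and
$|\alpha|_{C^1}$ are at most $\delta_0$.

\begin{lemma}\label{lemma:dichotomy}
There is $\delta\in(0,\delta_0)$ with the following property. If
$(\mu,T)\in\mathcal S$ has size at most $\delta$, then in
$\{\|z\|\geq\frac14\}$ the current $T$ consists of two graphs of
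$C^{1,\beta}$ norm at most $\delta_0$. Moreover, it is of one of two
kinds.
\begin{enumerate}
\item $T$ is \emph{split}: it is the sum of two graphs over the closed
discs, of $C^{1,\beta}$ norm at most $\delta_0$, and $c=0$.
\item $T$ is a \emph{neck}: it is an embedded copy of
$[0,1]\times\mathbf S^{n-1}$ with smooth interior, and $c\in
K\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with sizes tending to
zero and with $\mu_j\to\mu\in\mathcal I$. The first assertion holds for
large $j$ by Allard's Theorem. Apply Theorem \ref{thm:structure}. In
its first alternative, $\Gamma_1$ bounds a special Lagrangian disc, so
$c=0$. In its second, $\Gamma_1$ is homologous in $T_j$ to a cycle
whose rescalings converge to a translate of the cycle in Lemma
\ref{lemma:neckflux}. Thus $r_j^{-n}c$ converges to the flux of a
Lawlor neck, and $c\in K\setminus\{0\}$ for large $j$. Either way there
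is a contradiction.
\end{proof}

The following elementary fact replaces the eigenvalue estimates of the
usual gluing constructions.

\begin{lemma}\label{lemma:flux}
Let $L$ be a neck and let $u\in C^1(L)$ be harmonic with
$\int_{\Gamma_1}\star\dif u=0$. Then the intervals $u(\Gamma_1)$ and
$u(\Gamma_2)$ intersect.
\end{lemma}

\begin{proof}
If not, choose a regular value $t$ between them. Then $\{u=t\}$,
oriented as the boundary of $\{u\leq t\}$, is homologous to
$\pm\Gamma_1$. The integral of the closed form $\star\dif u$ over it is
$\int_{\{u=t\}}|\nabla u|>0$, a contradiction.
\end{proof}

\subsection{Existence and Uniqueness}

\begin{prop}\label{prop:local}
There is $\eps>0$ such that, for all $s$, $\varphi\in\mathcal E$ and
$c\in K$ of norm less than $\eps$, exactly one element
$T(s,\varphi,c)$ of $\mathcal S$ has size at most $\delta$ and data
$(s,\varphi,c)$. It depends continuously on the data, and
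$T(0,0,0)=D_1+D_2$.
\end{prop}

\begin{proof}
Only elements of size at most $\delta$ are considered.

\medskip\noindent\textsc{Step 1:} \emph{A sequence whose data converge
has a convergent subsequence.} The masses $T_j(\Re\Omega_{\mu_j})$ are
bounded, by Stokes' theorem. So a subsequence converges in the flat
norm, and the limit is calibrated by lower semicontinuity of mass. By
Lemma \ref{lemma:dichotomy}, the potentials $h_{i,j}$ are bounded in
$C^{2,\beta}$ on $\{\frac14\leq|x|\leq1\}$. Hence they may be assumed
to converge in $C^2$ to functions $h_i\in C^{2,\beta}$. Subtracting the
two equations shows that $h_{i,j}-h_i$ satisfies a uniformly elliptic
linear equation, with coefficients bounded in $C^{0,\beta}$ and right
hand side tending to zero in $C^{0,\beta}$. Its values on $S$ tend to
zero in $C^{2,\beta}$. The Schauder estimates now give convergence in
$C^{2,\beta}(\mathcal A)$.

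\medskip\noindent\textsc{Step 2:} \emph{The case $c=0$.} Such an
element is split, so its potentials solve the Dirichlet problems
$F_\mu(\dif h_i)=0$, $h_i|_S=\varphi_i$, on the two discs. The
difference of two solutions satisfies a linear elliptic equation with
no term of order zero, so the solution is unique. For small $s$ and
$\varphi$ it exists, and is differentiable in $\varphi$, by
\eqref{eqn:lin} and the Implicit Function Theorem.

In particular, the only element with data $(\mu,0,0)$, $\mu\in\mathcal
I$, is $D_1+D_2$. By Step 1 and the compactness of $\mathcal I$, one
can therefore choose $\eps$ so that every element with $s$, $\varphi$
and $c$ of norm less than $\eps$ has size less than $\delta/2$.

\medskip\noindent\textsc{Step 3:} \emph{The data are local coordinates
near any neck $L$ of size less than $\delta$.} Choose a Weinstein chart
for $L$ which over $\{\frac13\leq|x|\leq1\}$ is given by $\xi\mapsto
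G_i(\alpha_i+\xi)$. By Allard's Theorem, the elements of $\mathcal S$
near $L$ are exactly the graphs of the small closed forms $\sigma\in
C^{1,\beta}(L)$ with $F_\mu(\sigma)=0$. Near the boundary, this
equation is the smooth equation for a graph over $P_i$, evaluated at
$\alpha_i+\sigma$. So $\sigma\mapsto(F_\mu(\sigma),\varphi,c)$ is a
smooth map into $C^{0,\beta}(L)\times\mathcal E\times\R$, with $\C$ in
place of $\R$ if $n=2$. It suffices to show that its derivative at
$\sigma=0$ is invertible.

If $n\geq3$, every closed form on $L$ is exact. If $n=2$, the
derivative of $\Im c$ is the period of $\sigma$, which identifies the
closed forms modulo the exact ones with $\R$. Thus by \eqref{eqn:lin},
it remains to solve the problem
\begin{equation}\label{eqn:bvp}
\Delta_Lu=f,\qquad u|_{\Gamma_1}=\psi_1,\qquad
u|_{\Gamma_2}=\psi_2+d,\qquad\int_{\Gamma_1}\star\dif u=a
\end{equation}
uniquely for $u\in C^{2,\beta}(L)$ and $d\in\R$, given $f\in
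C^{0,\beta}(L)$, $\psi\in\mathcal E$ and $a\in\R$. Being a multiple of
the linearization of $F_\mu$, the operator $\Delta_L$ has $C^{0,\beta}$
coefficients up to the boundary. So the first three conditions have a
unique solution for each $d$. The last integral is an affine function
of $d$. Its slope is non-zero, by Lemma \ref{lemma:flux} applied to the
harmonic function equal to $0$ on $\Gamma_1$ and $1$ on $\Gamma_2$.
Hence exactly one $d$ gives the value $a$.

\medskip\noindent\textsc{Step 4:} \emph{Counting the necks.} If the
angle criterion fails, there are no necks and $K=\{0\}$. Assume that it
holds. The set of data $(\mu,\varphi,c)$ with $c\in K\setminus\{0\}$
and with $s,\varphi,c$ of norm less than $\eps$ is connected. By Steps
1 to 3, the necks with such data map to this set by a proper local
homeomorphism. The number of necks with given data is therefore
constant. It will be computed at the flat structure with all
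$\theta_j=\pi/n$, with $\varphi=0$, and with $c$ small, real and
positive.

One neck with these data is the part in $\bar U$ of the Harvey--Lawson
submanifold \cite{hl}
\[
L_c=\big\{wx\;:\;x\in\mathbf S^{n-1},\ w\in\C,\ 0<\arg w<\pi/n,\
\mathrm{Vol}(B^n)\,\Im(w^n)=c\big\}.
\]
Indeed, its flux is $c$, its potentials are radial, and its size tends
to zero with $c$.

Let $L$ be any neck with the same data. It will be identified by means
of the moment map of $SO(n)$, as was done for complete submanifolds in
\cite{jlee}, and for a torus action in \cite{imagi}. The functions
\[
q^jp^l-q^lp^j=\Im(\bar z^jz^l)
\]
are harmonic on $L$, because $L$ is minimal and its orthonormal frames
are unitary bases of $\C^n$. They vanish on $\partial L$, because $h_i$
is constant on $S$ and so has radial gradient there. Thus they vanish
on $L$. It follows that $h_1$ is radial on $\mathcal A$, so that this
part of $L$ is a union of spheres $w\mathbf S^{n-1}$ with $|\arg w|$
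small. Each sphere is homologous to $\Gamma_1$ and has flux
$\mathrm{Vol}(B^n)\,\Im(w^n)$. So $L$ agrees with $L_c$ there. The
interior of $L$ is a connected, real analytic, closed submanifold of
$U$, and hence is the component of $L_c\cap U$ containing this annulus.
The number of necks is therefore one.

\medskip Existence and uniqueness now hold for all small $c\in K$.
Continuity, including continuity at $c=0$, follows from uniqueness and
Step 1.
\end{proof}

\subsection{The Dirichlet-to-Neumann Map}

Let $\partial_r$ be the radial vector field of $\R^n$. In terms of the
potentials of $T(s,\varphi,c)$, define
\[
\mathcal N(s,\varphi,c)=\big(\partial_rh_1|_S,\ \partial_rh_2|_S\big)
\in C^{1,\beta}(S)^2 .
\]
This map is continuous and vanishes at the origin. For fixed $s$ and
$c$ it is differentiable in $\varphi$, by Steps 2 and 3 above. At the
origin its derivative sends $\psi$ to $(\partial_r\mathcal
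H\psi_1,\partial_r\mathcal H\psi_2)$, where $\mathcal H\psi_i$ is the
harmonic extension to $D_i$ for the metric of $M$.

\begin{prop}\label{prop:dn}
The derivative $\Dif_\varphi\mathcal N$ is continuous at the origin in
the operator norm.
\end{prop}

\begin{proof}
Let $(s_j,\varphi_j,c_j)\to0$, let $L_j$ be the corresponding
solutions, and let $\psi_j\in\mathcal E$ have norm one. The derivative
of $\mathcal N$ in the direction $\psi_j$ is the radial derivative of a
harmonic function $u_j$ on $L_j$. If $L_j$ is split, then $u_j$ has
boundary values $\psi_j$ on the two sheets, and $|u_j|\leq1$. If $L_j$
is a neck, then $u_j$ solves \eqref{eqn:bvp} with $f=0$ and $a=0$. In
this case Lemma \ref{lemma:flux} gives $|d|\leq2$, so $|u_j|\leq3$.

Work on the $i$-th sheet, subtracting $d$ if necessary, so that
$|u_j|\leq5$ and $u_j=\psi_{j,i}$ on $S$. Fix $t>0$. By Proposition
\ref{prop:local} and Allard's Theorem, over $\{t\leq|x|\leq1\}$ this
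sheet is a graph which tends to zero in $C^{1,\beta}$. The coefficients
of the linearized equation there converge in $C^{0,\beta}$ to those of
$\Delta_{D_i}$. By the Schauder estimates, the functions
$w_j=u_j-\mathcal H\psi_{j,i}$ are bounded in $C^{2,\beta}$ on compact
subsets of $\bar D_i\setminus\{0\}$, and $\Delta_{D_i}w_j\to0$ in
$C^{0,\beta}$ on these sets.

Any subsequential limit of the $w_j$ is a bounded harmonic function on
the punctured disc which vanishes on $S$. Since $n\geq2$, the puncture
is removable and the limit is zero. As $w_j=0$ on $S$, a second use of
the Schauder estimates gives $w_j\to0$ in $C^{2,\beta}(\mathcal A)$.
Thus $\partial_rw_j\to0$ in $C^{1,\beta}(S)$, as required.
\end{proof}

\section{Solving the Global Problem}

\subsection{Matching the Cauchy Data}

The Main Theorem and Theorem \ref{thm:fixed} are proved together. They
differ only in how the cokernel of the Laplacian is removed. For the
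Main Theorem, let $\chi_\nu=0$ and let $v_\nu$ be the characteristic
function of $\partial M_\nu$. For Theorem \ref{thm:fixed}, let
$v_\nu=0$ and let $\chi_\nu$ be a smooth function of integral one,
supported in the interior of $M_0\cap M_\nu$. In both cases
\begin{equation}\label{eqn:source}
\int_M\chi_\nu+\int_{\partial M}v_\nu>0 .
\end{equation}

Let $\mathcal B$ be the quotient of $C^{2,\beta}(M_0)$ by the locally
constant functions. Given $u\in\mathcal B$, $y\in H^1(M;\R)$ and
$c\in\prod K_e$, define $\alpha$ by \eqref{eqn:decomp}. Let
$\varphi_e(u)\in\mathcal E$ be the restrictions of $u$ to the two
spheres of the $e$-th double point, with their means removed. For
$b\in\R^\ell$ put
\[
\mathcal G(u,b\,;s,y,c)=\Big(F_s(\alpha)-\sum b_\nu\chi_\nu,\ \
\alpha(Z)-\sum b_\nu v_\nu,\ \
\big(\partial_ru-\mathcal N_e(s,\varphi_e(u),c_e)\big)_e\Big).
\]
Near the origin, this is a continuous map into
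$C^{0,\beta}(M_0)\times C^{1,\beta}(\partial M)\times
C^{1,\beta}(\Sigma)$, and it vanishes at the origin. It is
differentiable in $(u,b)$. By Proposition \ref{prop:dn}, this
derivative is continuous at the origin, where it equals
\begin{equation}\label{eqn:globallin}
(u,b)\longmapsto\Big(\Delta u-\sum b_\nu\chi_\nu,\ \
Zu-\sum b_\nu v_\nu,\ \ \partial_ru-\partial_r\mathcal H(u|_\Sigma)\Big).
\end{equation}

\begin{lemma}
The operator \eqref{eqn:globallin} is an isomorphism.
\end{lemma}

\begin{proof}
Let $(u,b)$ lie in the kernel, and extend $u$ harmonically over the
discs. The extension is $C^1$ across $\Sigma$. It is thus a weak
solution of $\Delta u=\sum b_\nu\chi_\nu$ on $M$, with $Zu=\sum b_\nu
v_\nu$. Integrating over $M_\nu$, and using \eqref{eqn:source} and the
fact that $Z$ points inwards, gives $b_\nu=0$. Then $u$ is locally
constant.

Now let $(f_1,f_2,f_3)$ lie in the target. By the extension theorem for
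H\"older traces, there is $u_0\in C^{2,\beta}(M_0)$, supported near
$\Sigma$, which satisfies $u_0=0$, $\partial_ru_0=f_3$ and $\Delta
u_0=f_1$ along $\Sigma$. The function $f=f_1-\Delta u_0$ extends by
zero to an element of $C^{0,\beta}(M)$. By \eqref{eqn:source}, $b$ can
be chosen so that the Neumann problem
\[
\Delta w=f+\sum b_\nu\chi_\nu,\qquad Zw=f_2+\sum b_\nu v_\nu
\]
has a solution $w\in C^{2,\beta}(M)$. Since $w$ is harmonic on the
discs, $(u_0+w,b)$ is mapped to $(f_1,f_2,f_3)$.
\end{proof}

By the Implicit Function Theorem, for every small $(s,y,c)$ the
equation $\mathcal G=0$ has a unique small solution $(u,b)$, and this
solution is continuous in $(s,y,c)$. Define
\begin{equation}\label{eqn:solution}
T_{s,y,c}=\mathrm{graph}_{M_0}(\alpha)+\sum_eT_e(s,\varphi_e(u),c_e),
\end{equation}
where $T_e$ is given by Proposition \ref{prop:local}. Along $\Sigma$,
the tangential components of the inner and outer graphing forms agree
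by construction. Their radial components agree by the third component
of the equation $\mathcal G=0$. The boundaries along $\Sigma$ therefore
cancel. The current $T_{s,y,c}$ depends continuously on $(s,y,c)$ and
equals $M$ at the origin.

\subsection{Proof of the Main Theorem}

\noindent\textsc{Parts 2 and 3.} Here $\chi_\nu=0$ and there is no
parameter $s$. Thus $T_{y,c}$ is a special Lagrangian current with
boundary on $W_b$, with period $y$ and with fluxes $c$.

Conversely, let $(b,T)\in\mathcal M$ be close to $(0,M)$. By Section
2.3, over $M_0$ the current $T$ is the graph of a form
\eqref{eqn:decomp}, in which $u$, $y$ and $c$ are small and depend
continuously on $T$. The part of $T$ in the $e$-th copy of $\bar U$ is
an element of $\mathcal S$ of small size. Hence $c_e\in K_e$ by Lemma
\ref{lemma:dichotomy}, and this part is $T_e(\varphi_e(u),c_e)$ by
Proposition \ref{prop:local}. So $\mathcal G=0$, and uniqueness shows
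that $(b,T)$ is the solution \eqref{eqn:solution}. The two maps between
$(b,T)$ and $(y,c)$ are thus continuous and mutually inverse near the
base points. This proves Part 2.

Away from the double points and the boundary, and in particular across
$\Sigma$, the current $T_{y,c}$ is smooth and embedded by Allard's
Theorem. It is smooth up to the boundary by elliptic regularity for the
oblique condition $\alpha(Z)=b_\nu$. Near the $e$-th double point,
Lemma \ref{lemma:dichotomy} shows that it is a neck if $c_e\neq0$ and
is split if $c_e=0$. The two sheets of a split current meet
transversally at exactly one point. This proves Part 3.

\medskip\noindent\textsc{Part 1.} If every double point satisfies the
angle criterion, take $y=0$ and let all the $c_e$ tend to zero through
positive values. The currents $T_{0,c}$ are embedded special Lagrangian
submanifolds which converge to $M$, and their boundaries lie on
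scaffolds $W_b$ with $b\to0$.

Suppose instead that the criterion fails at some double point. Let
$T_j$ be oriented minimal submanifolds which converge to $M$ as
currents and as varifolds, with boundaries converging to $\partial M$.
Theorem \ref{thm:structure} applies in the chart at that point, and its
second alternative is excluded. So infinitely many of the $T_j$ have a
transverse double point, and are not embedded. \hfill\qedsymbol

\begin{proof}[Proof of Corollary \ref{cor:low}]
By Sard's theorem, for almost all translations $t_\nu\in\Rtn$ the
submanifolds $M_\nu+t_\nu$ are pairwise transverse. Since $2n-1<2n$ and
$3n<4n$, it can also be assumed that none meets the boundary of another
and that no three have a common point. Their union is then a nodal
special Lagrangian. It is regularizable, because the angle criterion is
automatic for $n\leq3$. Let $t_\nu\to0$ and take a diagonal sequence.
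\end{proof}

\subsection{Fixed Scaffolds and Closed Submanifolds}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Now $v_\nu=0$. Thus $T_{s,y,c}$ has boundary on $W$, and it is special
Lagrangian exactly when $b=0$. The argument for Parts 2 and 3 above
shows that the pairs $(s,T)$ near $(0,M)$ correspond homeomorphically
to the small $(s,y,c)$ for which $b=0$, and that they have the stated
structure. It remains to compute $b$.

Extend $\alpha$ over the discs to a small $C^1$ form $\tilde\alpha$ on
$M$. The graphs of $t\tilde\alpha$, $0\leq t\leq1$, have their
boundaries on $W$, where $\Im\Omega_s$ vanishes. By Stokes' theorem,
the integrals of $\Im\Omega_s$ over $M_\nu$ and over the graph of
$\tilde\alpha$ above $M_\nu$ are equal. The part of this graph above
$M_0$ contributes $b_\nu$. The discs of the $e$-th double point
contribute $c_e$ on the first sheet and $-c_e$ on the second. Hence
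\[
b_\nu=\int_{M_\nu}\Im\Omega_s-(\partial c)_\nu ,
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:joyce}]
Apply Theorem \ref{thm:fixed} with $N=0$ and $X'=X$. There are embedded
special Lagrangian submanifolds arbitrarily near $M$ exactly when the
linear equation $\partial c=0$ has a solution with every $c_e\in
K_e\setminus\{0\}$. This requires the angle criterion at each double
point, and then asks for a solution with every $c_e>0$.

If each edge lies on a directed cycle, the sum of such cycles is a
positive solution. Conversely, let $c$ be a positive solution and let
$e$ be an edge. No edge leaves the set of vertices that can be reached
from the head of $e$. Summing $(\partial c)_\nu=0$ over this set shows
that no edge enters it either. So the set contains the tail of $e$, and
$e$ lies on a directed cycle.
\end{proof}

\end{document}
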